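# Global weak solutions and entropy solutions in three-dimensional nonlinear thermoelasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global distributional solutions of three-dimensional adiabatic thermoelasticity, and of elastodynamics, for data of arbitrary size. The internal energy is frame indifferent and blows up as $\det F\to0$. It may be strictly polyconvex. The solutions conserve momentum and energy locally and are injective almost everywhere. Every piecewise smooth datum whose only singularity is a sufficiently strong impact has infinitely many global entropy solutions. Such data approximate any smooth datum in the energy norm. Every smooth datum has global weak solutions that satisfy the entropy inequality after an arbitrarily short time.

## 1. Introduction

Let $\mathbb T=\mathbb R^3/\mathbb Z^3$. For a motion $y(t,x)$ with $y-x$ periodic, write $v=\partial_ty$, $F=\nabla y$ and $J=\det F$. Let $e(F,\eta)$ be the internal energy and $\Sigma=\partial_Fe$ the stress. Adiabatic thermoelasticity consists of the conservation laws
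$$\partial_tv=\operatorname{div}\Sigma,\qquad \partial_t\big(\tfrac12|v|^2+e\big)=\operatorname{div}(\Sigma^Tv),\tag{1}$$
with the Clausius–Duhem inequality $\partial_t\eta\ge0$ as entropy condition.

### Previous results

Global existence in nonlinear elastodynamics is one of Ball's open problems [1]. Classical solutions exist locally in time [2], and globally for small data under a null condition [3]. Large-data weak solutions are known in one dimension [4]. In several dimensions their existence has been open even for convex energies; see [5].

The large-data theory in several dimensions has been measure-valued. Demoulini, Stuart and Tzavaras [6] treated polyconvex elastodynamics. Christoforou, Galanopoulou and Tzavaras [7] constructed isentropic measure-valued solutions of (1) that dissipate energy, and asked for a scheme that conserves energy and increases entropy. Koumatos, Tzavaras and Vikelis [8] recently gave one for convex energies. Its limits are measure-valued and conserve the spatial integral of the energy, including a concentration defect. These three works exclude the physical condition $e\to\infty$ as $J\to0$.

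Mao and Qu [9] used convex integration to construct nonzero weak solutions of two-dimensional elastodynamics from zero data. More is known for fluids: non-uniqueness for Riemann data [10], admissible isentropic flows for dense sets of data [11], and incompressible flows with the global energy inequality for all data [12].

### Results

We assume
$$e(F,\eta)=W(F,\eta)+k(\eta)J^{-\beta},$$
where $\beta>0$ and $k>0$ is smooth. The function $W\ge0$ is $C^2$ on $\mathbb R^{3\times3}\times\mathbb R$ and smooth where $J>0$. For some $p>3$, with positive constants locally uniform in $\eta$, it satisfies:

- **(H1)** $W(QF,\eta)=W(F,\eta)$ for $Q\in SO(3)$.
- **(H2)** $W\ge c|F|^p-C$, $\ |\partial_F^2W|\le C(1+|F|)^{p-2}$, and $|\partial_\eta W|\le C(1+|F|)^p$.
- **(H3)** $\partial_FW\,F^T\ge(c\lambda_{\min}(F)^p-C)I$ when $J>0$, where $\lambda_{\min}$ is the least singular value.

No convexity is required. A strictly polyconvex example with a stress-free state is
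$$e=|F|^4+|F|^2+|\operatorname{cof}F|^2+\exp(\eta)J^{-\beta}.$$

A **global weak solution** with data $(y_0,v_0,\eta_0)$ is a continuous pair $(y,\eta)$ with initial values $(y_0,\eta_0)$ such that:

- $v\in L^\infty_tL^2_x$, $F\in L^\infty_tL^p_x$, $\eta$ is bounded, and $J>0$ a.e.;
- $e$, $\Sigma$ and $\Sigma^Tv$ are integrable on $(0,t)\times\mathbb T$ for every $t$;
- (1) holds in distributions on $[0,\infty)\times\mathbb T$, with initial values $v_0$ and $\frac12|v_0|^2+e(F_0,\eta_0)$.

It is an **entropy solution** if also $\partial_t\eta\ge0$.

Throughout, $y_0$ is a smooth diffeomorphism with $y_0-x$ periodic, and $\eta_0$ is smooth. Let $\Gamma\subset\mathbb T$ be a nonempty smooth closed surface, with unit normal $\mathsf n$ pointing to its $+$ side. Its deformed normal is $\nu=F_0^{-T}\mathsf n/|F_0^{-T}\mathsf n|$. If $v_0$ jumps across $\Gamma$ by $[v_0]=v_0^+-v_0^-$, the *impact speed* is $V=-[v_0]\cdot\nu$.

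**Theorem 1.** *For every $A\ge1$ there is $V_0=V_0(e,A)$ with the following property. Let $v_0$ be smooth off $\Gamma$ and up to $\Gamma$ from each side. Suppose that on $\Gamma$*
$$|F_0|,\ |F_0^{-1}|,\ |\eta_0|\le A,\qquad V\ge V_0,\qquad |[v_0]|\le AV.$$
*Then there are infinitely many global entropy solutions, with $\eta$ strictly increasing in time.*

There is no size restriction away from $\Gamma$, and $V_0$ does not depend on $\Gamma$. Hence any smooth datum satisfies the hypothesis after its velocity is changed in an arbitrarily small ball, by an arbitrarily small amount in $L^2$.

**Theorem 2.** *Suppose $\partial_\eta e>0$. For all smooth data and all sufficiently small $t_0>0$, there are infinitely many global weak solutions with $\eta=\eta_0-t$ for $t\le t_0$ and $\eta$ strictly increasing for $t\ge t_0$.*

*In both theorems $y(t)$ is injective almost everywhere for every $t$. If $6/p+2/\beta<1$, it is a homeomorphism for every $t$.*

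Taking $e=e_0(F)+\exp\eta$ gives the same results for the isothermal system $\partial_t^2y=\operatorname{div}\partial_Fe_0(\nabla y)$. The entropy condition then becomes the local mechanical energy inequality.

To our knowledge, these are the first large-data global existence theorems for weak solutions of these systems in three dimensions.

**Limitations.** We do not obtain the entropy inequality from $t=0$ for arbitrary smooth data. We do not claim that the solutions are viscous limits. The singular term in $e$ is essential, so the everywhere finite energies of [6–8] are not covered.

### Method

The proof has three main parts.

1. Strong plane shocks remove any *compressive* stress error, together with any error in the energy flux (Sections 3–4).
2. A friction stress that is small in $L^1$ keeps a motion smooth for all time (Section 5).
3. A microstructure of interlocking hooks turns an arbitrary stress error into a compressive one, at a cost proportional to its $L^1$ norm (Section 6).

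We borrow subsolutions from De Lellis–Székelyhidi [13], laminates from Müller–Šverák [14], and loops from Gromov [15]. Section 6 uses disjoint tubes as in Mikado flows [16] and a regularized cavitation map [17]. Section 7 adapts the fan subsolutions of [10].

## 2. Subsolutions

The entropy $\eta(t,x)$ will always be prescribed, with values in a fixed compact interval. We usually suppress it. A constant is *structural* if it depends only on $e$ and this interval. Put
$$\tau=\Sigma F^T,\qquad T=\tau/J,\qquad \mathcal E(t)=\int\big(\tfrac12|v|^2+e\big)dx.$$
By (H1) and (H2), $\tau$ is symmetric and $|\tau|\le C(1+e)$.

A **relaxed motion** is a smooth pair $(y,S)$ with $J>0$, $SF^T$ symmetric, and $\partial_tv=\operatorname{div}S$. Its stress error is
$$R=\tau-SF^T.$$
Each $y(t)$ is a proper local diffeomorphism of $\mathbb R^3$, hence a diffeomorphism. Regard $\rho=1/J$, $u=v$, $T$ and $P=R/J$ as functions of $z=y(t,x)$. The Piola identity $\operatorname{div}_x(B(y)\operatorname{cof}F)=J(\operatorname{div}_zB)(y)$ makes the equation equivalent to
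$$\rho(\partial_tu+u\cdot\nabla u)=\operatorname{div}(T-P).\tag{2}$$
In particular, we may add to $P$ any multiple of $I$ that depends only on time.

For a vector field $f$ of mean zero, let $\mathcal Rf=\nabla w+\nabla w^T$, where $\Delta w+\nabla\operatorname{div}w=f$. Thus $\operatorname{div}\mathcal Rf=f$. By elliptic regularity, $\mathcal R$ maps $H^{-1}$ to $L^2$ and $L^4$ to $L^\infty$, and $\mathcal R\operatorname{div}$ is bounded on $C^{1/2}$.

A **state** is $Z=(v,F,S,E,q)$ with $J>0$, $SF^T$ symmetric, $E\in\mathbb R$ and $q\in\mathbb R^3$. Define
$$\kappa=E-\tfrac12|v|^2-e,\qquad r=q+S^Tv,\qquad \mathcal U=\{Z:\ R>0,\ \kappa>\operatorname{tr}R\}.$$
A **subsolution** is a smooth $\mathcal U$-valued field that comes from a relaxed motion and satisfies $\partial_tE+\operatorname{div}q=0$. When $R$, $\kappa$ and $r$ vanish, its equations become (1).

The **shape** of $Z\in\mathcal U$ is $(\eta,v,F,\kappa,R/\kappa)$. It belongs to the locally compact space
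$$\mathcal M=\{(\eta,v,F,\kappa,B):\ J>0,\ \kappa\ge0,\ B=B^T>0,\ \operatorname{tr}B<1\}.$$
A **weight** is a continuous function $\omega\ge1$ on $\mathcal M$. We evaluate weights at the shapes of states.

We use two kinds of fast variable:

- *static:* $\zeta_N=Nx\in\mathbb T$, with $\hat\nabla=\nabla_\zeta$ and $\hat\partial_t=0$;
- *wave:* $\zeta_N=N(n\cdot x-st)\in\mathbb R/\mathbb Z$, with $n\neq0$, $\hat\nabla=n\partial_\zeta$ and $\hat\partial_t=-s\partial_\zeta$.

**Lemma 3.** *Let $(y,S)$ be a relaxed motion. Let $w(t,x,\zeta)$ and $\hat S(t,x,\zeta)-S$ be smooth, have zero $\zeta$-mean, and vanish outside a compact time interval. In the wave case let them be supported in a small ball. Put $\hat v=v+\hat\partial_tw$ and $\hat F=F+\hat\nabla w$. Suppose that*
$$\det\hat F>0,\qquad \hat S\hat F^T\text{ is symmetric},\qquad \hat\partial_t\hat v=\widehat{\operatorname{div}}\,\hat S.$$
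*Then for large integers $N$ there are relaxed motions $(y_N,S_N)$, unchanged outside that time interval, such that uniformly*
$$y_N\to y,\qquad (v_N,F_N,S_N)-(\hat v,\hat F,\hat S)(t,x,\zeta_N)\to0.$$
*Likewise, profiles $(\hat E,\hat q)$ with mean $(E,q)$, the same support condition, and $\hat\partial_t\hat E+\widehat{\operatorname{div}}\,\hat q=0$ can be inserted while preserving $\partial_tE+\operatorname{div}q=0$. Finitely many waves in disjoint balls can be inserted at once.*

*Proof.* Call a field *small* if it is $O(1/N)$ and its spatial gradient is $O(1)$. A profile $g$ with zero $\zeta$-mean is the fast divergence of a smooth profile. Hence $g(t,x,\zeta_N)$ is a small field plus the divergence of a small field. Its integral over $\mathbb T$, with all time derivatives, decays faster than any power of $N$. A small field of mean zero is the divergence of a small field, by applying $\nabla\Delta^{-1}$.

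Set $y_N=y+N^{-1}w(t,x,\zeta_N)-c_N(t)$, with $c_N$ chosen so that $\int(y_N-y)dx=0$. Then $F_N-\hat F$ is small. So is $S'-\hat S$, where $S'=\hat S\hat F^TF_N^{-T}$.

In $\partial_tv_N-\operatorname{div}[\hat S(t,x,\zeta_N)]$ the terms of order $N$ cancel. The terms of order one have $\zeta$-mean $\partial_tv-\operatorname{div}S=0$. Thus $\partial_tv_N-\operatorname{div}S'=\operatorname{div}B$ with $B$ small.

The field $\tilde B=(BF_N^T/J_N)\circ y_N^{-1}$ is small, hence $O(N^{-1/2})$ in $C^{1/2}$. Take
$$S_N=S'+(\mathcal R\operatorname{div}\tilde B)(y_N)\operatorname{cof}F_N.$$

For the energy, subtract from $\hat E(t,x,\zeta_N)$ the function of time that restores the integral of $E$. The residual is again the divergence of a small field, which we subtract from $\hat q$. The same proof applies to finite sums with disjoint supports. ∎

## 3. Strong shocks

Fix $n\ne0$ and $s\in\mathbb R$. Let $\mathcal W(Z)$ be the set of states $Z'$, with the same $\eta$, such that for some $a\in\mathbb R^3$
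$$F'=F+a\otimes n,\quad v'=v-sa,\quad S'n=Sn+s^2a,\quad (q'-q)\cdot n=s(E'-E).\tag{3}$$
Given (3), $S'F'^T$ is symmetric exactly when $B=(S'-S)F^T+Sn\otimes a$ is symmetric. The third condition in (3) prescribes $BF^{-T}n$ linearly in $a$. Hence $\mathcal W(Z)$ is the part of an affine space $Z+\mathcal L(Z)$ where $J'>0$. The linear space $\mathcal L(Z)$ has constant dimension and depends smoothly on $Z$.

A **splitting** of $Z\in\mathcal U$ is a convex combination $Z=\lambda Z^++(1-\lambda)Z^-$ such that, for some $(n,s)$, both $Z^\pm$ lie in the component of $Z$ in $\mathcal U\cap\mathcal W(Z)$. A **laminate** is a probability measure obtained from $\delta_Z$ by finitely many successive splittings. We write $\mathbb E$ for its expectation and $Z'$ for its variable.

**Lemma 4.** *Let the shape of $Z\in\mathcal U$ lie in a compact set $\mathcal K\subset\mathcal M$. Let $|\nu|=1$, $n=F^T\nu$, and let $\omega$ be a weight. For $s\ge s_0(\mathcal K)$, the component of $Z$ in $\mathcal U\cap\mathcal W(Z)$ contains states $Z^+$ of each of the following kinds, with $\omega\kappa(Z^+)$ arbitrarily small. Here $K=\frac12s^2|a|^2$ and $\Delta E=E^+-E$.*

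**(C)** $\ a=-\nu+o(1)$, $\quad\Delta E=(\frac12+o(1))s^2$, $\quad S^+F^T=-s^2(\nu\otimes\nu+o(1))$.

**(F)** $\ |a|\asymp s^{2/(p-2)}$, $\quad1+c_1-o(1)\le\Delta E/K\le2+o(1)$, $\quad|S^+|=o(K)$, $\quad|n||S^{+T}a|\le C_1K$.

*The constants $c_1\in(0,1)$ and $C_1$ are structural. The asymptotics as $s\to\infty$ are uniform in $Z$ and $\nu$. The flux $q^+$ is restricted only by (3).*

*Proof.* Write $a=b+(j-1)\nu$ with $b\perp\nu$. Then $J'=Jj$ and $F'^T\nu=jn$. Define
$$G(a)=e(F+a\otimes n)-Sn\cdot a-\tfrac12s^2|a|^2.$$
The stress condition in (3) is equivalent to $R'\nu=j\nabla G(a)$. Also
$$\partial_jG=\partial_jW-J\pi-Sn\cdot\nu+s^2(1-j),\qquad \pi=\beta k(Jj)^{-\beta-1}.\tag{4}$$
The restriction of the quadratic form $R'$ to $\nu^\perp$ is free, and so is $E'$. Therefore $\mathcal U\cap\mathcal W(Z)$ projects onto $\{j>0,\ \partial_jG>0\}$ with convex fibres. The components of these two open sets correspond.

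*Reaching critical points.* For large $s$ the following hold.

1. On $b=0$, $\frac12\le j\le1$, we have $\partial_j^2G<0$. Since $\partial_jG=\nu\cdot R\nu>0$ at $j=1$, we have $\partial_jG>0$ on this segment.
2. By (H3), $\partial_jW=\nu\cdot\partial_FW(F')F'^T\nu/j\ge-C/j$. Hence $\partial_jG>0$ for all $b$ when $j_s\le j\le\frac12$, where $j_s=Cs^{-2/(\beta+1)}$.
3. If $j\le j_s$ and $|b|=O(s^{2/(p-2)})$, then $\partial_j^2G\ge cj^{-\beta-2}-Cs^2>0$.

Let $a^*$ be a critical point of $G$ with $j^*\le\frac12$ and $|b^*|=O(s^{2/(p-2)})$. For small $\epsilon>0$, the polygonal path
$$(b,j):\ (0,1)\to(0,\tfrac12)\to(b^*,\tfrac12)\to(b^*,j^*+\epsilon)$$
lies in $\{\partial_jG>0\}$. At its endpoint, $j\nabla G=\epsilon d+o(\epsilon)$ with $d\cdot\nu>0$.

Choose $R^+=\epsilon B+o(\epsilon)$ with $B>0$ and $B\nu=d$, and set $\kappa^+=2\operatorname{tr}R^+$. As $\epsilon\to0$ the shape converges in $\mathcal M$, so $\omega\kappa(Z^+)\to0$. It remains to find critical points and check the asymptotics for the limiting states. These satisfy
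$$S^+=\partial_FW(F^+)-\pi\operatorname{cof}F^+,\qquad \Delta E=K+e(F^+)-sv\cdot a+O(1).$$

*Kind (C).* For $|b|\le1$, $\partial_jG$ has a unique zero $j(b)\in(0,j_s)$, which is continuous in $b$. Since $\nabla_bG=O(1)-s^2b$, Brouwer's theorem gives a critical point with $b=O(s^{-2})$. By (4), $J\pi=(1+o(1))s^2$. Moreover $(\operatorname{cof}F^+)F^T=J\nu\otimes\nu+o(1)$ and $e(F^+)=O(1)+Jj\pi/\beta=o(s^2)$. This proves (C).

*Kind (F).* Minimize $G$ over $0<j\le\frac12$. A minimizer exists because $G\to\infty$ as $j\to0$ or $|b|\to\infty$. By item 2 it is interior.

Put $\varrho=(s/|n|)^{2/(p-2)}$, so that $K=\frac12\varrho^{p-2}(|a||n|)^2$. Testing with $j=\frac12$ and $|a||n|$ a small structural multiple of $\varrho$ gives $\min G\le-c\varrho^p$. Together with (H2), this yields, for large $s$ and with structural constants,
$$c\varrho\le|a||n|\le C\varrho,\qquad c_1K\le e(F^+)\le K.$$

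By (H1), $a\mapsto W(a\otimes n)$ is radial, so $\nu\cdot\partial_FW(b\otimes n)n=0$. Since $F^+=b\otimes n+O(1)$, (H2) gives $\partial_jW=O(s^2)$. Then (4) gives $\pi=O(s^2)$. The two bounds on $S^+$ follow from
$$|\partial_FW(F^+)|\le C\varrho^{p-1},\qquad \operatorname{cof}F^+=O(|a|),\qquad (\operatorname{cof}F^+)^Ta=JF^{-1}a.\qquad∎$$

For $\mu>0$ define
$$Z^-=Z-\frac{\mu}{\Delta E}(Z^+-Z),\qquad\lambda=\frac{\mu}{\mu+\Delta E}.$$
Uniformly for bounded $\mu$, Lemma 4 gives $(v^-,F^-)=(v,F)+o(1)\mu$ and
$$(R^-,\kappa^-)=(R,\kappa)+o(1)\mu-\mu\begin{cases}(2\nu\otimes\nu,1)&\text{for (C)},\\(0,1)&\text{for (F)}.\end{cases}\tag{5}$$
This defines a splitting whenever the segment $[Z,Z^-]$ lies in $\mathcal U$.

**Lemma 5.** *For each compact $\mathcal K\subset\mathcal M$ there is $C_{\mathcal K}$ with the following property. For every $Z\in\mathcal U$ with shape in $\mathcal K$, every weight $\omega$ and every $\delta>0$, there is a laminate with*
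$$\mathbb E\,\omega\kappa(Z')\le\delta,\qquad \mathbb E\big(|Z'-Z|+|r'-r|\big)\le C_{\mathcal K}\,\kappa(Z).$$

*Proof.* Let $\mathcal C$ be the convex cone $\{(R,\kappa):R>0,\ \kappa>\operatorname{tr}R\}$. By diagonalizing $R$, each element of $\mathcal C$ is a positive combination of three vectors $(2\nu\otimes\nu,1)$ and the vector $(0,1)$. Subtracting these four terms in this order traces a path in $\overline{\mathcal C}$.

Let $Y_0=(R_0,\kappa_0)$ be the errors of $Z$. There is $\gamma=\gamma(\mathcal K)\in(0,1)$ with $\operatorname{dist}(Y_0,\partial\mathcal C)\ge\gamma\kappa_0$. We split repeatedly, always continuing from $Z^-$. We claim that after $i$ rounds of four splittings, the errors $Y_i$ of this state can be made to satisfy
$$|Y_i-2^{-i}Y_0|\le\tfrac\gamma4\,2^{-i}\kappa_0.$$

This bound implies $Y_i-2^{-i-1}Y_0\in\mathcal C$. Subtract that element using (5). The four coefficients $\mu$ have sum at most $2^{-i}\kappa_0$. Without the $o(1)$ terms, the path stays in $2^{-i-1}Y_0+\overline{\mathcal C}$.

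If the $o(1)$ terms are at most $\gamma/8$, the induction closes. Moreover $\kappa\le2^{1-i}\kappa_0$ and $\operatorname{dist}((R,\kappa),\partial\mathcal C)\ge\gamma\kappa/8$ along the path. The total drift of $(v,F)$ over all rounds is $o(1)\kappa_0$. Thus all shapes stay in one compact set determined by $\mathcal K$, and a single large $s$ works in every round.

Take $q^+-q=s\Delta E\,n/|n|^2$. As $s$ is fixed, each splitting moves $Z$ and $r$ by at most $C\mu$ in expectation. Summing gives the second estimate. The first follows by taking enough rounds and making every $\omega\kappa(Z^+)$ small. ∎

**Lemma 6.** *There is a structural $\vartheta_1<1$ such that, for every $Z\in\mathcal U$, weight $\omega$ and $\delta>0$, there is a laminate with*
$$\mathbb E|r'|\le\vartheta_1|r|,\qquad\mathbb E|Z'-Z|\le|r|,\qquad\mathbb E\,\omega\kappa(Z')\le\omega\kappa(Z)+\delta.$$

*Proof.* Assume $r\ne0$. Choose $\nu$ so that $n=F^T\nu$ points along $r$, and use kind (F) with
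$$q^+-q=sS^{+T}a+s\big(\Delta E-n\cdot S^{+T}a\big)\frac n{|n|^2}=:\frac{s\Delta E}{|n|}\,m.$$
This satisfies (3). We have $m\cdot r=|r|$, and $|m|\le C_2$ with $C_2$ structural.

Take $\mu=\epsilon|r||n|/s$, with $\epsilon>0$ fixed. As $s\to\infty$, $\mu\to0$ and all components of $Z^-$ except $q^-$ converge to those of $Z$. So we have a splitting, the third estimate holds, and $r^-=r-\epsilon|r|m+o(1)$.

On the other side,
$$r^+=q+S^{+T}v+s\big(\Delta E-n\cdot S^{+T}a\big)\frac n{|n|^2},\qquad n\cdot S^{+T}a=(2+o(1))K.$$
Hence $\lambda|r^+|\le\frac{1-c_1}{1+c_1}\epsilon|r|+o(1)$, and
$$\mathbb E|r'|\le\Big(1-\epsilon+\tfrac12C_2^2\epsilon^2+\tfrac{1-c_1}{1+c_1}\epsilon\Big)|r|+o(1).$$
Also $\mathbb E|Z'-Z|\le2C_2\epsilon|r|+o(1)$. Choose a small structural $\epsilon$, then a large $s$. ∎

## 4. From subsolutions to solutions

**Proposition 7.** *Let $Z$ be a subsolution on a bounded open time interval, with shapes in a compact subset of $\mathcal M$ and $q\in L^1$. For every $\delta>0$ there are subsolutions $Z_i$, each equal to $Z$ near the endpoints, such that:*

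- *$Z_i\to Z_\infty$ in $L^1$, and $y_i\to y_\infty$ uniformly with $|y_\infty-y|\le\delta$;*
- *$Z_\infty$ satisfies $J>0$, $R=0$, $\kappa=0$ and $r=0$ almost everywhere.*

*Proof.* By a partition of unity on $\mathcal M$, fix a weight $\omega$ such that the last bound in Lemma 5 can be taken to be $\omega\kappa(Z)$. Put $\mathcal D=|r|+\omega\kappa$. Apply Lemma 5, then apply Lemma 6 to each atom. The resulting laminate has $\mathbb E|Z'-Z|\le2\mathcal D(Z)$, and $\mathbb E\mathcal D(Z')$ exceeds $\vartheta_1\mathcal D(Z)$ by arbitrarily little. So there are structural $c>0$ and $\vartheta<1$ such that every state in $\mathcal U$ has a laminate with
$$\mathbb E\big[\mathcal D(Z')+c|Z'-Z|\big]\le\vartheta\mathcal D(Z).\tag{6}$$

Write $X=(t,x)$ and $\Phi(X,Z')=\mathcal D(Z')+c|Z'-Z(X)|$. Let $\Phi_l(X,Z')$ be the infimum of $\mathbb E\Phi(X,\cdot)$ over laminates of depth at most $l$ starting from $Z'$.

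Let $\Pi(Z')$ be the orthogonal projection onto $\mathcal L(Z')$. Applying $\Pi$ to the increments of a splitting, and of its connecting paths, transfers it to all nearby states and nearby values of $\eta$. By induction each $\Phi_l$ is upper semicontinuous. Also $0\le\Phi_{l+1}\le\Phi_l\le\Phi$.

*Claim.* Let $\tilde Z$ be a subsolution equal to $Z$ near the endpoints. For every $\epsilon>0$ there is another such subsolution $Z'$ with $|y'-\tilde y|\le\epsilon$ and
$$\int\Phi_l(X,Z')\,dX\le\int\Phi_{l+1}(X,\tilde Z)\,dX+\epsilon.$$

Let $X_0$ be a Lebesgue point of $\Phi_{l+1}(X,\tilde Z(X))$, and let $Z_0=\tilde Z(X_0)$. Choose a splitting for which $\lambda\Phi_l(X_0,Z^+)+(1-\lambda)\Phi_l(X_0,Z^-)$ is close to $\Phi_{l+1}(X_0,Z_0)$. Choose a smooth path $\Upsilon:[-1,1]\to\mathcal L(Z_0)$ with
$$\Upsilon(0)=0,\qquad\Upsilon(\pm1)=Z^\pm-Z_0,\qquad Z_0+\Upsilon\subset\mathcal U.$$

Deform the zero function on $\mathbb R/\mathbb Z$ as follows. First grow two thin spikes of heights $\pm1$. Then widen them into plateaus with lengths in the ratio $\lambda:(1-\lambda)$, until they nearly fill the circle. The compositions with $\Upsilon$ have arbitrarily small means, which we subtract.

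This gives a smooth family of mean-zero loops $\gamma_\chi$ in $\mathcal L(Z_0)$, $0\le\chi\le1$, with $\gamma_0=0$ and $Z_0+\gamma_\chi\subset\mathcal U$. The distribution of $Z_0+\gamma_1$ is as close as we wish to the splitting.

On a small ball about $X_0$ set
$$\hat Z(X,\zeta)=\tilde Z(X)+\Pi(\tilde Z(X))\gamma_{\chi(X)}(\zeta),$$
where $\chi$ is a cutoff equal to $1$ on most of the ball. This profile lies in $\mathcal U$. By (3) it satisfies the hypotheses of Lemma 3, with $\partial_\zeta w=a$. By upper semicontinuity and local boundedness, on all sufficiently small balls the average of $\Phi_l(X,\hat Z)$ exceeds that of $\Phi_{l+1}(X,\tilde Z)$ by as little as we wish.

By Vitali's theorem, choose finitely many disjoint such balls, outside which $\Phi_l(X,\tilde Z)$ has arbitrarily small integral. Apply Lemma 3. For large $N$ the result lies in $\mathcal U$, by compactness. Equidistribution of $\zeta_N$ and upper semicontinuity prove the claim.

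By (6) and dominated convergence, $\lim_l\int\Phi_l(X,Z)\le\vartheta\int\mathcal D(Z)$. Fix $\vartheta'\in(\vartheta,1)$. Finitely many applications of the claim give a subsolution $Z_1$, with $y_1$ arbitrarily close to $y$, such that
$$\int\mathcal D(Z_1)+c\int|Z_1-Z|\le\vartheta'\int\mathcal D(Z).$$

Iterate. The sequence is Cauchy in $L^1$, and $\mathcal D(Z_i)\to0$ in $L^1$. Along a subsequence both convergences hold almost everywhere. Since $e(F_i)\le E_i$, the limit has $J>0$ almost everywhere. Since $|R|+|r|\le\kappa+|r|\le\mathcal D$, all its errors vanish. ∎

## 5. A small friction stress keeps the motion smooth

Write $Du=\frac12(\nabla u+\nabla u^T)$. We need the inequality
$$\|u\cdot\nabla u\|_2\le C\|u\|_2\|Du\|_\infty.\tag{7}$$
To prove it, put $M=u\otimes u$. Then
$$\partial_iM_{jk}+\partial_jM_{ki}+\partial_kM_{ij}=2\big(u_i(Du)_{jk}+u_j(Du)_{ki}+u_k(Du)_{ij}\big).$$
The symbol of the left side multiplies a quadratic form by a nonzero linear form, so it is injective. Plancherel's theorem gives $\|\nabla M\|_2\le C\|u\|_2\|Du\|_\infty$. Since $|\nabla M|^2\ge2|u|^2|\nabla u|^2$, (7) follows.

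**Proposition 8.** *Fix smooth data. Let $0<\epsilon<1$ and $\eta=\eta_0+\epsilon(1-\exp(-t))$. There is a relaxed motion on $[0,\infty)$ with these data and*
$$P(0)=0,\qquad\|P(t)\|_{L^1}\le2\epsilon,\qquad\mathcal E(t)\le\mathcal E(0)+C\epsilon,$$
*where $C$ is independent of $t$ and $\epsilon$.*

*Proof.* For a motion with constant total momentum, put $f=\rho(\partial_tu+u\cdot\nabla u)-\operatorname{div}T$. Let $\|f\|_*$ be the infimum of $\|B\|_{L^1}$ over smooth symmetric $B$ with $\operatorname{div}B=f$. Then $\|f\|_*\le C\|f\|_{H^{-1}}$.

It suffices to achieve the energy bound with $f(0)=0$ and $\|f(t)\|_*<2\epsilon$. Indeed, a suitable $P$ at time $t'$ extends to nearby times as $P-\mathcal R(f(t)-f(t'))$. These choices can be joined by a partition of unity in time.

On a short interval $[0,t_1]$ take $y=y_0+tv_0+\frac12t^2\operatorname{div}\Sigma(F_0,\eta_0)$. We now describe a step from $t_i$ to $t_{i+1}$.

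*The equation.* Freeze the Eulerian stress $T_i(z)=T(t_i,z)$. Let $\mathcal V$ be spanned by $u(t_i)$ and the trigonometric vector fields with frequencies in $[-N,N]^3$. Choose an even $m$ such that $\|Dw\|_\infty\le2\|Dw\|_m$ on $\mathcal V$. Put
$$\Lambda=\Big(N^{-m}+\int|Du|^m\Big)^{1/m},\qquad B=\Lambda^{1-m}|Du|^{m-2}Du.$$
Then
$$\|Du\|_\infty\le2\Lambda,\qquad\|B\|_1\le1,\qquad\int B:Du\ge\Lambda-1/N\ge0.$$

Give $\mathcal V$ the inner product $\langle w,w'\rangle=\int\rho\,w\cdot w'$, with norm $\|\cdot\|$. Define $b,g\in\mathcal V$ by
$$\langle b,w\rangle=\int(\operatorname{div}T_i-\rho u\cdot\nabla u)\cdot w,\qquad\langle g,w\rangle=\epsilon\int B:Dw\qquad(w\in\mathcal V).$$
Solve
$$\partial_ty=u(t,y),\qquad\partial_tu=b-\sigma g,\qquad\sigma=(1+\|g\|^2/N)^{-1/2}.$$
Since $\int\rho\phi\,dz=\int\phi(y)\,dx$, this is a smooth ODE for $(y-x,u)\in C^0\times\mathcal V$. It conserves momentum, and $y(t)$ is a smooth diffeomorphism. Stop at the first time $t_{i+1}$ at which
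$$\int_{t_i}^t(1+\Lambda)\,dt'=1\qquad\text{or}\qquad\|T(t)-T_i\|_1=\epsilon/4.\tag{8}$$

*Bounds independent of $N$.* Let $C_i$ denote constants that may depend on $\epsilon$ and the state at $t_i$, but not on $N$. Until stopping, $\rho$ and $1/\rho$ are bounded by $C_i$. Testing with $u$ gives
$$\frac d{dt}\frac12\|u\|^2=\int\operatorname{div}T_i\cdot u-\sigma\epsilon\int B:Du.\tag{9}$$
Hence $\|u\|\le C_i$, and the solution exists until $t_{i+1}$. By (7), $\|b\|\le C_i(1+\Lambda)$.

We have $\epsilon\dot\Lambda=\langle g,b\rangle-\sigma\|g\|^2$. As long as $\|b\|\le\sqrt N/4$, this implies
$$\epsilon\dot\Lambda+\tfrac12\sigma\|g\|^2\le\|b\|^2\le C_i(1+\Lambda)^2.$$
To see this, use $\sigma\|g\|\ge\sqrt{N/2}$ when $\|g\|\ge\sqrt N$. Otherwise use $\sigma\ge1/\sqrt2$ and Young's inequality.

Divide by $1+\Lambda$ and use (8). This gives $\Lambda\le C_i$, so for large $N$ the condition on $b$ persists. Since $1-\sigma\le\sigma\|g\|^2/N$, we conclude that
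$$\Lambda\le C_i,\qquad\int_{t_i}^{t_{i+1}}(1-\sigma)\,dt\le C_i/N,\qquad\|\partial_tu\|\le C_i\sqrt N.$$

*The residual.* Put $h=\rho(\partial_tu+u\cdot\nabla u)-\operatorname{div}T_i$. Then $\|h\|_2\le C_i\sqrt N$. Let $K_N$ be convolution with the product Fejér kernel of degree $N$. The Galerkin equation gives $K_Nh=\sigma\epsilon\operatorname{div}K_NB$. Also $\|h-K_Nh\|_{H^{-1}}\le C\|h\|_2/N$. For large $N$, therefore,
$$\|f\|_*\le\epsilon+\epsilon/4+C_iN^{-1/2}\le3\epsilon/2.$$

*The energy.* We have $\frac d{dt}\int e\,dx=\int T:Du\,dz+\int\partial_\eta e\,\partial_t\eta\,dx$. With (8) and (9), this gives
$$\dot{\mathcal E}+\tfrac\epsilon2\Lambda\le N^{-1}+(1-\sigma)\Lambda+C\epsilon\exp(-t)(1+\mathcal E).$$
Choose $N$ so that the first two terms on the right have integral at most $2^{-i}\epsilon$ over this step. Gronwall's inequality yields, across all steps,
$$\mathcal E(t)+\tfrac\epsilon2\int_{t_1}^t\Lambda\le\mathcal E(0)+C\epsilon.$$

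*The steps do not accumulate.* Suppose $t_i\to t^*<\infty$. Then $\int^{t^*}\|Du\|_\infty dt<\infty$. The identity $\partial_t|F\xi|^2=2F\xi\cdot(Du)F\xi$ bounds $F$ and $F^{-1}$ uniformly. Korn's inequality then gives $\|\partial_tF\|_2\le C\Lambda$.

Thus $F(t)$ converges in $L^2$, and the uniformly bi-Lipschitz maps $y(t)$ converge uniformly. It follows that the Eulerian stress $T(t)$ converges in $L^1$. Neither condition in (8) can then occur for large $i$, a contradiction.

*The junctions.* The motion is $C^1$ and piecewise smooth in time. Near each $t_i$, mollify it in time with a narrow even kernel and patch with a cutoff. This preserves momentum. Up to an arbitrarily small uniform error, the new residual is either the old one or a convex combination of $f(t_i-)$ and $f(t_i+)$. The energy changes arbitrarily little. ∎

## 6. Making the error compressive

The next lemma describes a chain of hooks. The chain transmits tension, although the stress between the hooks is compressive.

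**Lemma 9.** *On the cylinder $\mathcal Y=(\mathbb R/\mathbb Z)\times\mathbb R^2$ there are a smooth embedding $\iota:\mathbb R^3\to\mathcal Y$ and a smooth, compactly supported, symmetric field $T_*$ such that*
$$\operatorname{div}T_*=0,\qquad\int T_*=\mathbf e_1\otimes\mathbf e_1,\qquad T_*\le0\ \text{ outside }H:=\iota(B_1).$$

*Proof.* The arc $(s,\sin(4\pi s/3),0)$, $0\le s\le\frac32$, embeds in $\mathcal Y$. A thin neighbourhood of it is diffeomorphic to $\mathbb R^3$, so we can choose $\iota$ with the arc inside $H$. A lift $\tilde H\subset\mathbb R^3$ contains $0$ and $\frac32\mathbf e_1$.

Let $\psi\ge0$ be a radial mollifier with small support, and put $g=\mathbf e_1(\psi(z)-\psi(z-\frac32\mathbf e_1))$. On a connected open set, a test function of integral zero is the divergence of a test field. Thus $g=\operatorname{div}B$ with $B\in C_c^\infty(\tilde H)$, and integration by parts gives $\int B=\frac32\mathbf e_1\otimes\mathbf e_1$.

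This integral is symmetric. Hence $B_{ij}-B_{ji}=\partial_lM_{ijl}$, with $M\in C_c^\infty(\tilde H)$ antisymmetric in $i,j$. Belinfante's formula
$$A_{ij}=B_{ij}-\tfrac12\partial_l(M_{ijl}-M_{ilj}-M_{jli})$$
gives a symmetric field with the same divergence and integral as $B$. Project to $\mathcal Y$ the field
$$T_*=A-\mathbf e_1\otimes\mathbf e_1\int_0^{1/2}\psi(z-s\mathbf e_1)\,ds.$$
Its divergence vanishes because $\frac12\mathbf e_1=\frac32\mathbf e_1$ in $\mathcal Y$. The other two properties are immediate. ∎

For a relaxed motion put $\mathcal G(t)=\mathcal E(t)+2\int\operatorname{tr}R\,dx$. Note that $\int\operatorname{tr}R\,dx=\int\operatorname{tr}P\,dz$.

**Lemma 10.** *Consider a relaxed motion on $[0,\infty)$ and an open interval $\mathcal J\Subset(0,\infty)$. Let $\alpha(t,z)\ge0$ be smooth with compact support in $\mathcal J\times\mathbb T$, and let $\delta>0$. There is a relaxed motion, unchanged outside $\mathcal J$, with*
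$$P'(t,z)\ge P(t,z)+(\alpha(t,z)-\delta)I,\qquad\mathcal G'(t)\le\mathcal G(t)+C\int\alpha(t,z)\,dz+\delta.$$
*Here primes refer to the new motion, and $C$ is structural.*

*Proof.* In this proof $c$ and $C$ are structural. Constants $K$ may depend on the given motion on $\overline{\mathcal J}$, but not on the parameters $M$ and $L$ below.

*Step 1: one hook.* Choose a smooth $\psi\ge0$ with compact support in $[0,\infty)$, with $\psi=2$ on $[0,1]$ and $-\frac12\le\psi'\le0$. For $M\ge0$ let
$$\phi_M(\xi)=\xi+\psi(|\xi|)\frac{M\xi}{\sqrt{1+M^2|\xi|^2}}.$$
This is a diffeomorphism. Its singular values lie between $\frac12$ and $C+CM/(1+M|\xi|)$. If $\phi_M(\xi)\in B_1$, then $M|\xi|<1/\sqrt3$ and all singular values are at least $M$.

Let $F$ be any rotation of a value of the deformation gradient on $\overline{\mathcal J}\times\mathbb T$, and let $U=(FF^T)^{1/2}$. For $\chi\in[0,1]$, let $\Xi$ be the time-$\chi$ flow of the field $-(\log U)(z-\iota(0))$, cut off near $\iota(0)$. When $\chi=1$, the matrix $\nabla\Xi\,F=U^{-1}F$ is a rotation near $\iota(0)$. Define
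$$\Psi=(\iota\circ\phi_M\circ\iota^{-1})\circ\Xi,\qquad\hat F=\nabla\Psi\,F,$$
where the first factor is extended by the identity. We use only parameters with $M=0$ or $\chi=1$.

Let $\mathcal O\subset\mathcal Y$ be a bounded round tube containing the supports of $T_*$ and $\Psi-\mathrm{id}$. Then:

- (a) $T(\hat F)\ge-KI$ everywhere;
- (b) $J^{-1}\int_{\mathcal O}(1+e(\hat F))\,dz\le K+CM^{p-3}$;
- (c) if $M\ge K$ and $\Psi(z)\in H$, then $T(\hat F(z))\ge cM^{p-3}I$.

Property (a) follows from (H3) and $\det\hat F\ge1/K$.

For (b), we may assume $\chi=1$. Outside a small fixed neighbourhood of $\iota(0)$, the integrand is bounded by $K$. Inside it, the substitution $z'=\Xi(z)$ absorbs the factor $J^{-1}$, and $F$ enters only through the rotation $U^{-1}F$. The remaining integral is at most
$$C+C\int_{\mathbb R^3}\frac{M^p}{(1+M|\xi|)^p}\,d\xi\le C+CM^{p-3}.$$

For (c), if $M\ge K$ then $\Psi^{-1}(H)$ lies in that neighbourhood. All singular values of $\hat F$ on $\Psi^{-1}(H)$ are then between $cM$ and $CM$, and (H3) applies.

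*Step 2: a periodic cell.* There are primitive vectors $d_1,\dots,d_m\in\mathbb Z^3$ and smooth functions $c_i(F)\ge0$ such that, on the relevant compact set of $F$,
$$\sum c_i\le6,\qquad\sum c_i\,b_i\otimes b_i\ge I,\qquad b_i=Fd_i/|Fd_i|.$$
Indeed, near each $F$ take three rational directions with almost orthogonal images and coefficient $2$. Then use a partition of unity.

Choose disjoint closed lines $\zeta_i+\mathbb Rd_i$ in $\mathbb T$. By Gram–Schmidt, choose rotations $Q_i(F)$, smooth in $F$, with $Q_i\mathbf e_1=b_i$.

Fix $(t,x)$ and evaluate $\alpha$ and $P$ at $(t,y(t,x))$. Work on the cell $\mathbb R^3/F\mathbb Z^3$, and denote averages over it by $\langle\cdot\rangle$. For a large integer $L$, put
$$\ell_i=|Fd_i|/L,\qquad\lambda_i=L\ell_i^3/J\le KL^{-2}.$$
The similarity $z\mapsto F\zeta_i+\ell_iQ_iz$ places $L$ periods of the lifted tube $\mathcal O$ along the $i$-th line. For large $L$ these tubes are disjoint and embedded.

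Let $T_i$ be the transplanted field $\lambda_i^{-1}Q_iT_*Q_i^T$. It is divergence free, and $\langle T_i\rangle=b_i\otimes b_i$.

Choose cutoffs $\chi_1,\chi_2,\chi_3\in C_c^\infty(\mathcal J)$. The first equals $1$ on the support of $\alpha$, and each of the others equals $1$ on the support of its predecessor. In the $i$-th tube, transplant the map of Step 1 with matrix $Q_i^TF$ and parameters
$$\chi=\chi_2(t),\qquad M_i=\chi_1(t)\Big(\frac{C_3(\alpha c_i+\delta/m)}{\lambda_i}\Big)^{1/(p-3)}.$$
Call the resulting diffeomorphism of the cell $\Psi$, and put $\hat F=\nabla\Psi\,F$. We regard $T(\hat F)$ as a function of the image point. By (c), for a structural $C_3$ and large $L$, we have $T(\hat F)\ge\alpha c_iT_i$ in the hooks whenever $\alpha>0$.

There is a smooth divergence-free symmetric field $B\ge0$ with $|\langle B\rangle|\le K/L$ such that, on the tubes,
$$B\ge T(F),\qquad B\ge T(F)-T(\hat F).$$
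By (a), we can take $B(F\zeta)=KF\operatorname{diag}(\gamma_1,\gamma_2,\gamma_3)(\zeta)F^T$. Here $\gamma_l$ is a cutoff that is independent of the $l$-th coordinate and equals $1$ on a $K/L$-neighbourhood of the lines. Its support can be chosen with measure $O(1/L)$.

Put $\Theta=\alpha\sum c_iT_i-\chi_3B$. Checking the hooks, the rest of the tubes, and their complement separately gives
$$T(\hat F)-T(F)-\Theta\ge0,\qquad\langle\Theta\rangle\ge(\alpha-K/L)I.\tag{10}$$

*Step 3: insertion.* Let $w$ be $\Psi(F\zeta)-F\zeta$ minus its mean. Put
$$\hat S=\big(T(F)-P+\Theta(\Psi(F\zeta))-\langle\Theta\rangle\big)\operatorname{cof}\hat F.$$
Both are smooth in $(t,x,\zeta)$. The matrix $\hat S\hat F^T$ is symmetric, and $\operatorname{div}_\zeta\hat S=0$ by the Piola identity.

The rows of $\Theta-\langle\Theta\rangle$ represent exact two-forms, so their pullbacks have mean zero. Also $\operatorname{cof}\hat F$ has mean $\operatorname{cof}F$. Hence $\hat S$ has mean $S$, and the static case of Lemma 3 applies.

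By (10), the new error satisfies $\hat P\ge P+(\alpha-K/L)I$. The mean of $\hat R-R$ equals the mean of $\tau(\hat F)-\tau(F)$. By (b), the mean of $e+2\operatorname{tr}R$ therefore increases by at most
$$\sum_iJ\lambda_i(K+CM_i^{p-3})\le KL^{-2}+CJ(\alpha+\delta).$$
Integrate in $x$, take $L$ large, and then take $N$ large. The oscillatory integrals converge uniformly in $t$, and $y_N\to y$ uniformly. Renaming $\delta$ completes the proof. ∎

**Proposition 11.** *Fix smooth data and a smooth function $\kappa_0>0$ on $\mathbb T$. There is a subsolution on $[0,\infty)$, smooth up to $t=0$, with these data, with $\kappa(0)=\kappa_0$, and with $\eta$ bounded and strictly increasing.*

*Proof.* Take the motion of Proposition 8 and put $\alpha=(|P|^2+\epsilon^2)^{1/2}$. Choose $t'>0$ such that $|P|\le\epsilon$ on $[0,t']$. Choose locally finite cutoffs $\chi_l\in C_c^\infty(0,\infty)$ whose sum is at most $1$, and equals $1$ on $[t',\infty)$.

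Apply Lemma 10 successively to $\chi_l\alpha$, with tolerances $2^{-l}\epsilon$ and a locally finite family of intervals. The resulting error satisfies $P\ge-2\epsilon I$. Add $3\epsilon I$ to it. Now
$$R>0,\qquad R(0)=3\epsilon J(0)I,\qquad\mathcal G(t)\le\mathcal E(0)+C\epsilon.$$

Let $\bar E=\mathcal E(0)+\int\kappa_0$, and take $\epsilon$ small. The function $\kappa_0+\mathcal E(0)-\mathcal E(t)$ exceeds $\operatorname{tr}R$ for small $t$. The function $2\operatorname{tr}R+\bar E-\mathcal G(t)$ exceeds it for all $t$. Both have integral $\bar E-\mathcal E(t)$. Define $\kappa$ by interpolating between them with a time cutoff.

Then $E=\frac12|v|^2+e+\kappa$ has constant integral. Set $q=-\nabla\Delta^{-1}\partial_tE$. ∎

## 7. The initial layer

**Lemma 12.** *Take $\eta=\eta_0+t^2$ in the setting of Theorem 1, and $\eta=\eta_0-t$ in that of Theorem 2. For small $t_0$ there is a subsolution on $(0,t_0]$ with shapes in a compact subset of $\mathcal M$ and $q\in L^1$. As $t\to0$, $y\to y_0$ uniformly and*
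$$(v,E)\to\big(v_0,\ \tfrac12|v_0|^2+e(F_0,\eta_0)\big)\quad\text{in }L^1.$$

*Proof for smooth data.* Let $y$ be the cubic Taylor polynomial in $t$ of the formal solution of $\partial_t^2y=\operatorname{div}\Sigma$. The residual is $O(t^2)$ and has mean zero. So (2) holds with $P=\epsilon tI+O(t^2)$. Put
$$\kappa=\mathcal E(0)-\mathcal E(t)=t\int\partial_\eta e(F_0,\eta_0)\,dx+O(t^2),\qquad q=-\nabla\Delta^{-1}\partial_tE.$$
All the claims hold for small $\epsilon$ and $t_0$.

*Proof for impact data.* Choose a smooth even function $h$, positive exactly on $(-1,1)$ and nonincreasing on $[0,\infty)$. Require $h=\frac9{10}$ on $[-1+\delta_0,1-\delta_0]$, where $\delta_0<\frac12$. Put
$$\bar h=\int h,\qquad H(\xi)=\bar h^{-1}\int_{-\infty}^\xi h,\qquad g=H-\xi H'-\tfrac12,\qquad h_2(\xi)=\int_{-\infty}^\xi\sigma^2h'(\sigma)\,d\sigma.$$
Then $g$ is odd and $h/4\le h_2\le h$. Fix $\delta_0$ so small that
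$$\tfrac12\bar h^2\int_{-1}^1\big(\tfrac14-g^2\big)\ge0.7,\qquad\int(1-h)h\le0.2.\tag{11}$$
This is possible because the limits as $\delta_0\to0$ are $0.81$ and $0.18$.

Near $\Gamma$, let $x'$ be the nearest point of $\Gamma$ and $\mathsf d$ the signed distance. With coefficients evaluated at $x'$, put
$$n=F_0^T\nu,\qquad a_0=[v_0]/V,\qquad s=V/\bar h,\qquad\xi=\frac{|n|\mathsf d}{st},\qquad j=1-h(\xi).$$
Note that $a_0\cdot\nu=-1$ and $1\le|a_0|\le A$.

*The leading order.* Extend $v_0^\pm$ smoothly across $\Gamma$, and let $y^\pm$ be the corresponding cubic Taylor polynomials. Use them outside the layer $|\xi|\le1$. Near $\Gamma$ set
$$y=y^-+H(\xi)(y^+-y^-)+t^2h(\xi)b(x'),$$
with $b$ to be chosen. In the layer, $F$ and $v$ are smooth functions of $(t,x',\xi)$ up to $t=0$. Their values at $t=0$ are
$$F^*=F_0+h\,a_0\otimes n,\qquad v^*=\tfrac12(v_0^++v_0^-)+g[v_0].$$
In particular $\det F^*=j\det F_0$, so $J$ is bounded below for small $t$.

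For a vector $d$ let $\mathcal S(d)=d\otimes\nu+\nu\otimes d-(d\cdot\nu)\nu\otimes\nu$, so that $\mathcal S(d)\nu=d$. Define
$$R_0=js^2h_2\Big(a_0\otimes a_0+\tfrac1{10}(I-\nu\otimes\nu)\Big)+j\,\mathcal S\big((\Sigma(F^*)-\Sigma(F_0))n\big),$$
where $\Sigma$ is evaluated at $\eta_0(x')$. The last term is $O(h)$, with a constant depending only on $e$ and $A$. For large $V_0$, therefore, $cs^2hI\le R_0\le Cs^2hI$.

Put $S=\Sigma(F)-R_0F^{-T}$. Since $F^{*-T}n=\nu/j$, at $t=0$ we have $Sn=\Sigma(F_0)n+s^2h_2a_0$. Thus $\partial_tv$ and $\operatorname{div}S$ have the same leading term $t^{-1}s\xi^2h'a_0$. The residual $\partial_tv-\operatorname{div}S$ equals $f_0(x',\xi)+O(t)$ in the layer, with $f_0$ smooth and supported in $|\xi|\le1$. Outside the layer it is $O(t^2)$.

*The correction.* The term $t^2hb$ contributes $(2h-2\xi h'+\xi^2h'')b$ to $f_0$ through $\partial_tv$. Through $\operatorname{div}S$ it contributes the $\xi$-derivative of a compactly supported function. It therefore changes $\int f_0\,d\xi$ by $6\bar hb$. Choose $b$ so that this integral vanishes.

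Add $tR_1$ to the stress error, where
$$R_1=-sj\,\mathcal S\Big(\int_{-1}^\xi f_0\Big).$$
This cancels $f_0$. The remaining residual is $O(t)$ in a layer of volume $O(t)$, and $O(t^2)$ elsewhere. Its $L^4$ norm is $O(t^{5/4})$.

Remove the mean of the residual by translating $y$ by a function of time of size $O(t^4)$. Apply $\mathcal R$ in Eulerian coordinates and add $\epsilon tI$ to $P$. We obtain a relaxed motion with
$$R=R_0+tR_1+\epsilon tJI+o(t)\quad\text{uniformly}.$$
The continuous field $R_1$ vanishes where $h=0$. Hence, for small $t$,
$$\tfrac12R_0+c\epsilon tI\le R\le\tfrac32R_0+C\epsilon tI.\tag{12}$$

*The energy.* Compare $y$ with $y^\pm$ on the two sides of $\Gamma$. At $t=0$, the energy of the latter changes at the rate $-\int_\Gamma\Sigma(F_0)\mathsf n\cdot[v_0]$. Since $g$ is odd,
$$\mathcal E(t)+2\int\operatorname{tr}R_0\,dx-\mathcal E(0)=t\int_\Gamma\frac s{|n|}\left[\int_{-1}^1\Big(\tfrac12|[v_0]|^2\big(g^2-\tfrac14\big)+2\operatorname{tr}R_0\Big)d\xi+O(1)\right]+O(t^2).$$
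The $O(1)$ term contains that rate and the change of $e$ in the layer. It is bounded in terms of $e$ and $A$.

We have $[v_0]=s\bar ha_0$ and $\operatorname{tr}R_0\le\frac65(1-h)hs^2|a_0|^2+O(1)$. By (11), the bracket is at most $-0.22\,s^2|a_0|^2+O(1)$. It is negative once $V_0(e,A)$ is large. Consequently
$$\kappa_1(t):=\mathcal E(0)-\mathcal E(t)-2\int\operatorname{tr}R_0\,dx$$
is positive and comparable to $t$.

Set $\kappa=2\operatorname{tr}R_0+\kappa_1(t)$. For small $\epsilon$, (12) gives $R\ge c\kappa I$ and $\operatorname{tr}R\le\frac34\kappa$. So the shapes lie in a compact set.

Finally, $\int E=\mathcal E(0)$. The derivative $\partial_tE$ is $O(1/t)$ in the layer and $O(1)$ outside it. Hence $q=-\nabla\Delta^{-1}\partial_tE$ is bounded in $L^1(\mathbb T)$. The initial values are attained because the layer shrinks to $\Gamma$. ∎

## 8. Proof of Theorems 1 and 2

Take the subsolution of Lemma 12. At $t_0$ it is smooth and has $\kappa>0$, so Proposition 11 continues it to $[t_0,\infty)$. The fields $y,v,\eta,E$ are continuous at $t_0$. Hence
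$$\partial_tv=\operatorname{div}S,\qquad\partial_tE+\operatorname{div}q=0$$
hold on $[0,\infty)\times\mathbb T$ with the required initial values, and $\int E\,dx=\mathcal E(0)$.

Apply Proposition 7 on $(0,t_0)$ and on each interval $(t_0+l,t_0+l+1)$, $l=0,1,\dots$. The modifications are compactly supported solutions of these linear equations, and they converge in $L^1$. The equations and the initial values therefore persist. In the limit,
$$S=\Sigma,\qquad E=\tfrac12|v|^2+e,\qquad q=-\Sigma^Tv,$$
and all three are locally integrable. Every approximation satisfies $\mathcal E(t)\le\mathcal E(0)$, which gives the bounds on $v$ and $F$. We have a global weak solution with the prescribed entropy.

The limit motion differs from that of the subsolution on $(0,t_0)$, because the latter has energy strictly below $\mathcal E(0)$. It can also be chosen arbitrarily close to it. Hence there are infinitely many solutions.

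It remains to prove invertibility. For each $t$, the map $y(t)$ is a uniform limit of diffeomorphisms $y_i$ with $\int(|F_i|^p+J_i^{-\beta})\le C$. Since $p>3$, $J_i\rightharpoonup J$ in $L^{p/3}$. Thus $\int J=1$, and by convexity $\int J^{-\beta}\le C$, so $J>0$ almost everywhere.

The map $y(t):\mathbb T\to\mathbb T$ is onto. The area formula, valid for continuous $W^{1,p}$ maps with $p>3$ [18], gives
$$\int_{\mathbb T}\#\,y(t)^{-1}(z)\,dz=\int_{\mathbb T}J\,dx=1.$$
So almost every point has exactly one preimage. Since $J>0$ almost everywhere, $y(t)$ is injective outside a null set.

If $6/p+2/\beta<1$, choose $\sigma>3$ with $2\sigma/p+(\sigma-1)/\beta\le1$. Hölder's inequality gives
$$\int|\nabla y_i^{-1}|^\sigma dz=\int|\operatorname{cof}F_i|^\sigma J_i^{1-\sigma}dx\le C.$$
The inverses are therefore equicontinuous, and a subsequence converges to a continuous inverse of $y(t)$. ∎
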